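\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,booktabs,mathrsfs}
\usepackage[margin=1.05in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\def\eps{\varepsilon}
\def\le{\leqslant}\def\ge{\geqslant}
\newcommand{\E}{\mathop{\mathbb E}}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\M}{\mathfrak M}
\newcommand{\fE}{\mathfrak E}

\begin{document}
\title[A prime and $k$-th powers]{Sums of a prime and $k$-th powers:\\ product sets and bilinear forms}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{11P55, 11P05, 11P32, 11N36}
\keywords{Waring problem, Goldbach problem, Hardy--Littlewood method, Harman's sieve.}

\begin{abstract}
When $k$ is large and $s\ge 1.47k$, we show that the number of representations of a large integer as the sum of a prime and $s$ positive $k$-th powers is at least a constant multiple of its expected size. For every $k\ge5$ the condition $s\ge 1.81k+2$ suffices. The coefficient of $k$ previously available was $2.134\ldots$, or $1.961\ldots$ under the generalised Riemann hypothesis.
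\end{abstract}
\maketitle

\section{Introduction}
Several conjectures in the third memoir of Hardy and Littlewood \cite{HL} on \emph{Partitio Numerorum} concern equations of the shape
\[
n=p+x_1^k+\ldots+x_s^k,
\]
with $p$ prime and $x_j\in\mathbb N$. Let $r_{k,s}(n)$ be the number of solutions. Their heuristics predict that $r_{k,2}(n)>0$ for all large $n$, and that for $s\ge3$ and large $n$ one has
\begin{equation}\label{1.1}
r_{k,s}(n)\gg n^{s/k}/\log n .
\end{equation}
The problem with two squares was settled by Hooley \cite{Ho} and Linnik \cite{Li}. Br\"udern and Wooley \cite{BW} were the first to prove \eqref{1.1} with $s$ linear in $k$. They require $s\ge ck+4$, where $c=2.134693\ldots$, and the generalised Riemann hypothesis (GRH) reduces their coefficient to $c'=1.961969\ldots$. These numbers solve $2c=2+\log(\theta c-1)$ with $\theta=5$ and $\theta=4$, where $\theta$ records a minor arc bound $n^{1-1/\theta+\eps}$ for the exponential sum over primes.

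Since then, Maynard, Pandey and Radziwi{\l}{\l} \cite{MPR} have obtained a bound corresponding to $\theta=24/5$, and a proof of GRH has been announced (see \cite{Liu}). We therefore regard $c'$ as the benchmark. None of our results uses any hypothesis on $L$-functions.

\begin{theorem}\label{thm1.1}
There is a number $k_0$ such that \eqref{1.1} holds whenever $k\ge k_0$ and $s\ge1.47k$.
\end{theorem}

We have not computed $k_0$. One half of our method works for each individual $k$, and it already passes the benchmark.

\begin{theorem}\label{thm1.2}
If $k\ge5$ and $s\ge1.81k+2$, then \eqref{1.1} holds.
\end{theorem}

\begin{theorem}\label{thm1.3}
If $5\le k\le20$ and $s\ge S(k)$, with $S(k)$ as in Table \ref{tab1}, then \eqref{1.1} holds.
\end{theorem}

\begin{table}[h]
\centering\small\setlength{\tabcolsep}{4.5pt}
\begin{tabular}{ccccccccccccccccc}
\toprule
$k$&5&6&7&8&9&10&11&12&13&14&15&16&17&18&19&20\\
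$S(k)$&8&10&12&14&16&17&20&21&23&25&27&29&31&32&34&36\\
\bottomrule
\end{tabular}\\[6pt]
\caption{Numbers of $k$-th powers in Theorem \ref{thm1.3}}\label{tab1}
\end{table}

For $k\le8$ these are the values that \cite[Theorem 1.4]{BW} obtains from GRH, and for $k\ge9$ they are smaller.

Square root cancellation confines the circle method to $s>k$, so the natural goal is \eqref{1.1} for $s\ge(1+o(1))k$. We do not reach this goal, still less the conjecture with $s=2$. Theorem \ref{thm1.1} reduces the excess over the barrier from about $0.96k$ to $0.47k$.

There are two new ingredients. The first is a mean value estimate for Weyl sums over products of small primes. The admissible exponents of Wooley \cite{Wo}, on which \cite{BW} rests, decay like $k\mathrm e^{1-t/k}$ with the order $t$ of the moment. For large $k$, those of Theorem \ref{thm3.1} below are at most $\frac{81}{16}k\mathrm e^{-3t/(2k)}+o(k)$. We draw the primes from disjoint intervals and count large values on the fibres of $\alpha\mapsto m^k\alpha$. This framework is due to Chow and Dietmann \cite{CD}, who used it to prove that $G(k)\ll k$ in Waring's problem, and it was refined by Davidson \cite{Da1}. A related two-modulus estimate of Wooley is known to us only through \cite{Da2}. Those works aim at high moments, whereas Theorem \ref{thm1.1} needs $t$ near $2.1k$. Our contribution is to show that a large fibre leads to a set that is nearly a Cartesian product, and to prove a strong estimate for Weyl sums on such products.

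The second ingredient concerns the prime. It was suggested in \cite{BW} that a prime-detecting sieve should be of help. We use Harman's sieve with the parameters of \cite{Ha1}. The resulting bilinear forms are estimated in mean over arbitrary sets by the geometry of numbers, an idea that we take from Maynard \cite{Ma}. Combined with the pruning by size of \cite{BW}, this has the effect of taking $\theta=10/3$.

The mean value estimate occupies Sections 2 and 3, which are needed for Theorem \ref{thm1.1} only, apart from the definitions at the start of Section 3. The sieve is set up in Section 4, and the major arcs are evaluated in Section 5. Sections 6 to 8 treat the minor arcs, and the theorems are deduced in Section 9. We write $e(z)=\mathrm e^{2\pi iz}$ and $\mathbb T=\mathbb R/\mathbb Z$. The symbol $\E$ denotes an arithmetic mean, and $|\cdot|$ also denotes cardinality or measure.

\section{Weyl sums on product sets}
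For $0<\delta\le1$ put
\begin{equation}\label{2.1}
w(\delta)=\frac{\delta(3-\delta)}{2(1+\delta)},\qquad
\tau(\delta)=\int_\delta^1\frac{\mathrm du}{w(u)}=\frac23\log\frac1\delta+\frac83\log\frac{3-\delta}2 .
\end{equation}
The function $w$ increases strictly to $w(1)=\frac12$, so that $\tau(\delta)\ge2(1-\delta)$.

We need three elementary facts. Let $p$ be an odd prime, let $\Phi(z)=\sum c_lz^l\in\mathbb Z[z]$, and let $T$ be the mean of $e(\Phi(z)/p^k)$ over $z$ modulo $p^k$.
\begin{itemize}
\item[(A)] If $v_p(c_1)<k$, and $v_p(c_1)<v_p(c_l)$ for all $l\ge2$, then $T=0$.
\item[(B)] If $v_p(c_2)<v_p(c_l)$ for all $l\ge3$, then $|T|^2\le p^{v_p(c_2)-k}$.
\end{itemize}
In (A), the polynomial $p^{-v_p(c_1)}(\Phi-c_0)$ permutes the residues modulo every power of $p$. For (B), apply (A) to $\Phi(z+h)-\Phi(z)$, whose mean vanishes unless $p^k\mid c_2h$. Finally, suppose that $G\ge0$ has period $Q$, and put $\widehat G(j)=\E_{z\bmod Q}G(z)e(-jz/Q)$. Poisson summation with a band-limited majorant gives
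\begin{equation}\label{2.2}
\sum_{|z|\le2N}G(z)\ll N\sum_{|j|\le Q/N}|\widehat G(j)|\qquad(N\ge1).
\end{equation}

\begin{lemma}\label{lem2.1}
Let $p>k\ge4$. Let $x_1\ne y_1$ be integers prime to $p$ with $v=v_p(y_1-x_1)\ge1$, and put $b=2v+1$. Given integers $\theta,\theta',u$ with $p\mid u$, put $G(x)=\theta x^k+\theta'(x+u)^k$ and $p^a=(\theta+\theta',\theta'u,p^k)$, and write
\[
S(j)=\E_{z,z'\bmod p^k}e\Bigl(\frac{G(y_1+p^bz')-G(x_1+p^bz)+j(z'-z)}{p^k}\Bigr).
\]
Then $|S(j)|\le p^{a+3b-k}$. Moreover $S(j)=0$ unless $p^a\mid j$, and $S(0)=0$ unless $a\ge k-2b$.
\end{lemma}

\begin{proof}
We have $G=p^aG_0$ with $G_0\in\mathbb Z[x]$, so (A) shows that $S(j)=0$ unless $p^a\mid j$. The other claims are trivial when $a\ge k-2b$. Suppose then that $a<k-2b$. Modulo $p$ one has $G_0\equiv Ax^k+Bx^{k-1}$ with $(A,B)\not\equiv(0,0)$. For $l=1,2,3$, the number $G_0^{(l)}(x_1)$ is thus congruent to a unit multiple of $kAx_1+(k-l)B$. Hence at most one of these three numbers is divisible by $p$.

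Suppose that $S(j)\ne0$. The mean factorises, and (A) applied to each factor gives
\[
p^{a+b}G_0'(x_1)\equiv-j\equiv p^{a+b}G_0'(y_1)\pmod{p^{a+2b}}.
\]
By Taylor's formula, it follows that $G_0''(x_1)\equiv-\frac12(y_1-x_1)G_0'''(x_1)\pmod{p^{v+1}}$. So $p\mid G_0''(x_1)$, whence $G_0'(x_1)$ and $G_0'''(x_1)$ are units. Therefore $j\ne0$ and $v_p(G_0''(x_1))=v$. By symmetry $v_p(G_0''(y_1))=v$ as well. Now (B) applies to both factors, with $v_p(c_2)=a+2b+v<a+3b$.
\end{proof}

\begin{lemma}\label{lem2.2}
There is an absolute constant $C$ with the following property. Let $0<\xi<\frac1{10}$, $K=6+1/\xi$ and $k\ge2K/\xi$. Let $p_i$ $(i\in I)$ be distinct primes exceeding $k$, and suppose that the numbers $q_i=p_i^k$ satisfy $q_i\le Y^\xi$ and $Y^K\le\prod q_i\le Y^{2K}$. Let $0<\delta\le1$, and let $\mathscr X_i\subset\mathbb Z/q_i\mathbb Z$ with $|\mathscr X_i|\ge q_i^\delta$. If $|a_x|\le1$, and $a_x=0$ unless $x$ is prime to every $p_i$, then
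\[
\E_{X_i\in\mathscr X_i\ (i\in I)}\Bigl|\frac1Y\sum_{1\le x\le Y}a_x\,e\Bigl(x^k\sum_{i\in I}\frac{X_i}{q_i}\Bigr)\Bigr|^2\ll_{k,|I|}Y^{C\xi-2w(\delta)} .
\]
\end{lemma}

\begin{proof}
Write $A\lesssim B$ when $A\ll Y^{C\xi}B$ for some absolute $C$. For $J\subset I$ put
\[
q_J=\prod_{i\in J}q_i,\qquad \phi_J(c)=\Bigl|\E_{X_i\in\mathscr X_i}e\Bigl(c\sum_{i\in J}X_i/q_i\Bigr)\Bigr|^2 .
\]
As $\prod p_i\le Y^\xi$, we may suppose that $a_x$ is supported on one reduced class modulo $\prod p_i$.

Put $H=Y^{2\delta/(1+\delta)}$, and choose $I_0\subset I$ so that $Q_0=q_{I_0}$ lies in $[Y/H,Y^{1+\xi}/H]$. At the cost of a factor $Q_0^{1-\delta}$, let the $X_i$ with $i\in I_0$ run over all residues. On expanding the square, only pairs with $x^k\equiv y^k\pmod{Q_0}$ survive, and for these $x\equiv y\pmod{Q_0}$ by Hensel's lemma. The mean in question is therefore
\begin{equation}\label{2.3}
\lesssim Q_0^{1-\delta}Y^{-2}\sum_{x,y}\phi_{I\setminus I_0}(y^k-x^k)^{1/2},
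\end{equation}
the sum being over such pairs in our class. Since $(Y/H)^{1-\delta}Y^{-1}=Y^{-2w(\delta)}$, it suffices to show that this sum is $\lesssim Y$. The terms with $x=y$ are acceptable.

For the other terms put $t=y-x$ and $v_i=v_{p_i}(t)\ge1$. There are $O(1)$ possibilities for the numbers $\min(v_i,k)$, and we fix one. Since $|t|\le Y$, the $q_i$ with $v_i>\xi k$ have product at most $Y^{1/\xi}$. We may thus choose disjoint sets $I_1,\dots,I_4\subset I\setminus I_0$, on which $v_i\le\xi k$, such that the numbers $Q_l=q_{I_l}$ satisfy
\[
Y^{1/(1+\delta)}\le Q_l\le Y^{\xi+1/(1+\delta)}.
\]
Independence of the $X_i$ gives $\phi_{I\setminus I_0}^{1/2}\le\frac12(\phi_{I_1}\phi_{I_2}+\phi_{I_3}\phi_{I_4})$, and by symmetry we consider only the first term. Let $B$ be the product of $p_i^{2v_i+1}$ over $i\in I_1\cup I_2$, so that $B\lesssim1$. Sort $x$ into classes modulo $B$, and $t$ into classes modulo $BQ_0$. Within one pair of classes we have $x=x_1+Bz$ and $t=t_1+BQ_0h$, with $|z|\le Y$ and $|h|\le2H$. Put $F_{l,h}(z)=\phi_{I_l}((x+t)^k-x^k)$, which has period $Q_l$ in both $z$ and $h$. By \eqref{2.2}, the Chinese remainder theorem and Cauchy's inequality,
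\[
\sum_{|h|\le2H}\sum_{|z|\le Y}F_{1,h}(z)F_{2,h}(z)\ll Y(\Sigma_1\Sigma_2)^{1/2},\qquad
\Sigma_1=\sum_{|h|\le2H}\ \sum_{|r|\le Q_1Q_2/Y}|\widehat F_{1,h}(r\overline{Q}_2)|^2 .
\]
Here $Q_2\overline Q_2\equiv1\pmod{Q_1}$, and $\Sigma_2$ is defined symmetrically. It remains to show that $\Sigma_1\lesssim1$.

Let $U=\lceil Y/(10Q_2)\rceil$, so that $H^{1/2}\lesssim U$. For each $r$ in the sum one has $|\E_{1\le u\le U}e(ru/Q_1)|\gg1$, and each residue modulo $Q_1$ occurs $\lesssim1$ times. Parseval's identity for the function $z\mapsto\E_uF_{1,h}(z+Q_2u)$ therefore gives
\begin{equation}\label{2.4}
\Sigma_1\lesssim\frac1U\sum_{|u|<U}\Gamma(u),\qquad \Gamma(u)=\sum_{|h|\le2H}\ \E_{z\bmod Q_1}F_{1,h}(z)F_{1,h}(z+Q_2u).
\end{equation}
By \eqref{2.2} again,
\[
\Gamma(u)\ll H\sum_{|j|\le Q_1/H}\Bigl|\E_{z,h\bmod Q_1}F_{1,h}(z)F_{1,h}(z+Q_2u)e(jh/Q_1)\Bigr| .
\]
Now $\phi_{I_1}(c)$ is the expectation of $e(c\sum_{i\in I_1}\theta_i/q_i)$, where $\theta_i$ is the difference of two independent random elements of $\mathscr X_i$. Each value of $\boldsymbol\theta=(\theta_i)$ has probability at most $Q_1^{-\delta}$. Expand the two factors in this way, with independent vectors $\boldsymbol\theta$ and $\boldsymbol\theta'$. For fixed $\boldsymbol\theta,\boldsymbol\theta'$, the mean over $z,h$ is a product over $i\in I_1$ of the means in Lemma \ref{lem2.1}, with $y_1=x_1+t_1$, with $BQ_2u$ in place of $u$, and with $j$ multiplied by a unit.

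Let $A=\prod p_i^{a_i}$, with $a_i$ as in that lemma. The product is at most $B^3A/Q_1$ in modulus, and vanishes unless $A\mid j$. So the terms with $j\ne0$ contribute $O(B^3)$ to $\Gamma(u)$. When $j=0$ the product vanishes unless $q_i\mid B^2(\theta_i+\theta_i')$ and $q_i\mid B^3\theta_i'u$ for all $i\in I_1$. This event has probability $\lesssim Q_1^{-\delta}\min(1,(u,Q_1)Q_1^{-\delta})$. As $Q_1^{2\delta}\ge H$, we obtain $\Gamma(0)\lesssim H^{1/2}\lesssim U$, and $\Gamma(u)\lesssim(u,Q_1)$ for $u\ne0$. Since $Q_1$ has $O(1)$ divisors, \eqref{2.4} yields $\Sigma_1\lesssim1$.
\end{proof}

\section{Admissible exponents}
Let $M$ be large. A \emph{$j$-box} is a set $\mathscr B=\mathscr P_1\times\dots\times\mathscr P_j$, where $\mathscr P_i$ is the set of primes in $(M_i,2M_i]$, and $M_1,\dots,M_j$ are distinct powers of $2$ in $[M,M^{1+1/j}]$. Any $R$ of the factors form an $R$-box. Put
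\[
g(\alpha)=g(\alpha;\mathscr B)=\E_{\mathbf p\in\mathscr B}e\bigl(\alpha(p_1\cdots p_j)^k\bigr).
\]
We call $\Delta_t\ge0$ \emph{admissible} for $t>0$ if, for each $\eps>0$ and all sufficiently large $j$, every $j$-box satisfies
\[
\int_{\mathbb T}|g(\alpha)|^t\dd\alpha\ll_jM^{j(\Delta_t-k+\eps)} .
\]
As $|g|\le1$, an exponent admissible for $t$ is admissible for all larger orders. When $t$ is even, the integral counts solutions of an equation in $2M^2$-smooth numbers of size $O(M^{j+1})$. Hence any exponent admissible for smooth Weyl sums, in the sense of \cite[\S2]{BW}, is admissible here. In particular, by Wooley's theorem in the form \cite[Lemma 2.2]{BW}, for $k\ge3$ and even $t$ the exponent
\begin{equation}\label{3.1}
\Delta_t=k\mathrm H(t/k),\qquad\text{where}\quad \mathrm H(u)+\log\mathrm H(u)=1-u,
\end{equation}
is admissible.

\begin{theorem}\label{thm3.1}
Let $0<\eps<\frac12$, and let $k$ be sufficiently large in terms of $\eps$. Then for $\eps\le\delta<1$ the exponent $(\delta+\eps)k$ is admissible for $t=\tau(\delta)k$.
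\end{theorem}

\begin{proof}
Let $j_0$ be large in terms of $k$ and $\eps$. We show, for every $j$-box, and uniformly for $V>0$ and $\eps\le\delta\le1$, that the set $\fE=\{\alpha:|g(\alpha)|\ge V\}$ satisfies
\begin{equation}\label{3.2}
|\fE|\ll_jM^{kj(\delta+\eps-1)+kj_0}V^{-k\tau(\delta)} .
\end{equation}
The theorem then follows by a dyadic dissection. We may suppose that $V=M^{-jW}$ with $W\ge0$. The bound is trivial for $j\le j_0$, and we use induction on $j$. It is enough to treat the $\delta\in[\eps,1]$ that minimises $\delta+\tau(\delta)W$. If $\delta\ge1-\eps$ there is nothing to prove. Otherwise \eqref{2.1} shows that $W\le w(\delta)$.

Put $\eps_1=\eps/10$. With $C$ as in Lemma \ref{lem2.2}, choose $\xi\in(0,\frac1{10})$, depending only on $\eps$, so that
\begin{equation}\label{3.3}
w(x+\eps_1/2)\ge w(x)+(C+4)\xi\qquad(0<x\le1-\eps).
\end{equation}
Write
\[
K=6+1/\xi,\quad R=\lfloor\xi j\rfloor,\quad u=\lceil Kj/k\rceil,\quad Y=M^j,\quad L=(\log M)^2,\quad\Lambda=k\log M .
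\]
Split $\mathscr B=\mathscr B'\times\mathscr B''$, where $\mathscr B'$ is an $R$-box, and put $g''=g(\cdot\,;\mathscr B'')$. For $\mathbf p\in\mathscr B'$ let $m(\mathbf p)=p_1\cdots p_R$. Then $g(\alpha)=\E_{\mathbf p\in\mathscr B'}g''(\alpha m(\mathbf p)^k)$.

\emph{The choice of a multiplier.} Let $\alpha\in\fE$. There is a power of $2$, say $D$ with $1\le D\le2|\mathscr B'|$, for which the set
\[
\mathscr G=\{\mathbf p\in\mathscr B':|g''(\alpha m(\mathbf p)^k)|\ge DV/L\}
\]
has at least $|\mathscr B'|/D$ elements, since otherwise $g(\alpha)\ll V/\log M$. For $\mathbf p\in\mathscr G$ and $S\subset\{1,\dots,R\}$, let $n_S$ be the number of elements of $\mathscr G$ that agree with $\mathbf p$ on $S$. For given $S$ and $i\notin S$, the inequality
\begin{equation}\label{3.4}
n_S\le4^R|\mathscr P_i|\,n_{S\cup\{i\}}
\end{equation}
fails for a proportion at most $4^{-R}$ of the $\mathbf p\in\mathscr G$. We may thus pick $\mathbf p\in\mathscr G$ satisfying \eqref{3.4} for all $S$ and $i$. Call $i\notin S$ \emph{rigid at $S$} if $n_S\le Rn_{S\cup\{i\}}$. This notion has two properties.
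\begin{itemize}
\item[(R1)] If $I$ is disjoint from $S$ and no $i\in I$ is rigid at $S$, then some $\mathbf p'\in\mathscr G$ agrees with $\mathbf p$ on $S$ and differs from it at every $i\in I$.
\item[(R2)] List the indices in any order, and suppose that $r$ of them are rigid at the set of their predecessors. Then $M^r\le DM$.
\end{itemize}
The first holds because $\sum_{i\in I}n_{S\cup\{i\}}<n_S$. For the second, multiply the successive ratios $n_S/n_{S\cup\{i\}}$ and use \eqref{3.4} to get $|\mathscr B'|/D\le|\mathscr G|\ll|\mathscr B'|(M/\log M)^{-r}$.

Partition $\fE$ into $O(M^{R+2})$ sets $\fE'$, on each of which $D$, $\mathbf p$ and the collection of rigid pairs $(S,i)$ are constant. Fix one such set, and write $m=m(\mathbf p)$ and $q_i=p_i^k$. Note that $\Lambda\le\log q_i\le(1+2/j)\Lambda$. A fibre of $\alpha\mapsto m^k\alpha$ consists of the points $\alpha_0+\sum X_i/q_i$, and it meets $\fE'$ in a set $\mathscr E\subset\prod_{i\le R}\mathbb Z/q_i\mathbb Z$. We claim that
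\begin{equation}\label{3.5}
|\mathscr E|\le M^{kR(\delta+3\eps_1)+4k}D^{k(1-\delta)} .
\end{equation}
Granted this, observe that $|g''|\ge DV/L$ on $m^k\fE'$. The inductive hypothesis gives
\[
|\fE'|\ll M^{-kR}\cdot M^{kR(\delta+3\eps_1)+4k}D^{k(1-\delta)}\cdot M^{k(j-R)(\delta+\eps-1)+kj_0}(DV/L)^{-k\tau(\delta)} .
\]
We have $\tau(\delta)\ge1-\delta$, and $R+3+4k\le7\eps_1kR$ since $k$ and $R$ are large. Summing over the sets $\fE'$ therefore yields \eqref{3.2}. It remains to prove \eqref{3.5}, and we suppose that $\mathscr E$ is not empty.

\emph{Regularisation.} Let $\pi_S$ be the projection that forgets the coordinates in $S$. The following device is standard (compare \cite{Al}). By pigeonholing, there is a set $\mathscr E_1\subset\mathscr E$ with $|\mathscr E_1|\ge|\mathscr E|M^{-o(1)}$, and there are numbers $e_S$, such that for every $S$ each point of $\mathscr E_1$ lies in a $\pi_S$-fibre of $\mathscr E$ of size between $e_S$ and $2e_S$. Repeatedly delete from $\mathscr E_1$ any $\pi_S$-fibre with fewer than $2^{-R-1}e_S|\mathscr E_1|/|\mathscr E|$ remaining points. As $\mathscr E_1$ meets at most $|\mathscr E|/e_S$ such fibres, at least half of it survives. In the surviving set $\mathscr E^*$, all non-empty $\pi_S$-fibres have size $e_SM^{o(1)}$.

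Put $h(S)=\log|\pi_S\mathscr E^*|$, and $d_S(i)=h(S)-h(S\cup\{i\})$ for $i\notin S$. When $S\subset S'$, every fibre of $\pi_S\mathscr E^*\to\pi_{S'}\mathscr E^*$ has logarithmic size $h(S)-h(S')+o(\Lambda)$. A fibre in direction $i$ can only grow when further coordinates are forgotten. Hence
\begin{equation}\label{3.6}
0\le d_S(i)\le d_{S'}(i)+o(\Lambda)\qquad(S\subset S',\ i\notin S').
\end{equation}

\emph{Large fibres are not products.} Let $I$ be a set of $u$ indices outside $S$, none of them rigid at $S$, and all satisfying $d_S(i)\ge(\delta+\eps_1)\Lambda$. We show that
\begin{equation}\label{3.7}
\sum_{i\in I}\bigl(d_{S\cup I\setminus\{i\}}(i)-d_S(i)\bigr)\ge\xi\log Y\ge\frac{\xi u\Lambda}{2K}.
\end{equation}
Let $\mathscr X$ be a fibre of $\pi_S\mathscr E^*\to\pi_{S\cup I}\mathscr E^*$, and let $\mathscr X_i$ be its projection to the coordinate $i\in I$. By \eqref{3.6},
\[
\log|\mathscr X|\ge\sum_{i\in I}d_S(i)-o(\Lambda),\qquad\log|\mathscr X_i|=d_{S\cup I\setminus\{i\}}(i)+o(\Lambda).
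\]
In particular $|\mathscr X_i|\ge q_i^{\delta+\eps_1/2}$. If the first inequality in \eqref{3.7} fails, then also $|\mathscr X|\ge Y^{-2\xi}\prod|\mathscr X_i|$.

Each point of $\mathscr X$ comes from some $\alpha\in\fE'$, for which (R1) supplies a tuple $\mathbf p'$ with $|g''(\alpha m(\mathbf p')^k)|\ge V/L$. One tuple $\mathbf p'$ serves for a proportion at least $M^{-R-1}$ of $\mathscr X$. The number $m'=m(\mathbf p')$ is divisible by $p_i$ for $i\in S$, and is prime to $p_i$ for $i\in I$. Thus $g''(\alpha m'^k)$ does not depend on the coordinates in $S$, and on $\mathscr X$ it equals $Y/|\mathscr B''|$ times the normalised sum in Lemma \ref{lem2.2}, formed with the sets $m'^k\mathscr X_i$. Since $|\mathscr B''|\ge YM^{-R-1}$, the mean in that lemma is at least
\[
Y^{-2\xi}M^{-3R-3}(V/L)^2\ge Y^{-2W-6\xi}.
\]
The hypotheses of the lemma hold by our choice of $u$ and $j_0$. So, by \eqref{3.3}, this mean is $O(Y^{-2w(\delta)-8\xi})$. As $W\le w(\delta)$, we have a contradiction, and \eqref{3.7} follows.

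\emph{Ordering the coordinates.} Start with $S=\emptyset$. While at least $\eps_1R$ indices remain, enlarge $S$ as follows.
\begin{itemize}
\item[(a)] If some index is rigid at $S$, adjoin it.
\item[(b)] Failing this, if $d_S(i)<(\delta+\eps_1)\Lambda$ for some $i$, adjoin $i$.
\item[(c)] Failing both, \eqref{3.7} holds for all sets $I$ of $u$ remaining indices. We have $u\le\eps_1R/2$ as $k$ is large. By averaging, there is a set $I'$ of $u-1$ remaining indices with
\[
\sum_{i\notin S\cup I'}\bigl(d_{S\cup I'}(i)-d_S(i)\bigr)\ge\frac{\xi\eps_1R\Lambda}{4K}.
\]
Adjoin the elements of $I'$.
\end{itemize}
Finally adjoin the indices that are left. By \eqref{3.6} and the bound $d_S(i)\le2\Lambda$, case (c) occurs at most $9K/(\xi\eps_1)$ times. Since $u\le2Kj/k$, it accounts for at most $\eps_1R$ indices when $k$ is large in terms of $\eps$. Now $h(\emptyset)$ is the sum of the $d_S(i)$ along our ordering, and each term is at most $(1+2/j)\Lambda$. If (a) occurs $r$ times, then
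\[
\log|\mathscr E|\le h(\emptyset)+o(\Lambda)\le\bigl((\delta+3\eps_1)R+(1-\delta)r+3\bigr)\Lambda .
\]
By (R2), this proves \eqref{3.5}.
\end{proof}

\section{A minorant for the primes}
From now on $n$ is large, and statements involving $\eps$ hold for every $\eps>0$. Sums of \emph{Type I} and \emph{Type II} are, respectively, sums of the shapes
\[
\sum_{m\le n^{3/5}}\xi_m\sum_{n/2\le lm<n}e(\alpha lm)\qquad\text{and}\qquad\sum_{m\le2n/L}\ \sum_{l\le L}\xi_m\zeta_l\,e(\alpha lm),
\]
where $\xi_m,\zeta_l\ll n^\eps$ and $n^{3/10}\ll L\ll n^{2/5}$. The next lemma is essentially Harman's \cite{Ha1}. We include the short calculation.

\begin{lemma}\label{lem4.1}
There is a constant $\gamma_0>\frac15$, and for each large $n$ a real function $\rho$ supported on the integers in $[n/2,n)$, such that $\rho$ and $F(\alpha)=\sum_h\rho(h)e(\alpha h)$ have the following properties.
\begin{itemize}
\item[(i)] The function $\rho$ is at most the indicator function of the primes, and $\sum|\rho(h)|\ll n/\log n$.
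\item[(ii)] If $q$ is fixed, $(a,q)=1$ and $\beta\ll1/n$, then
\[
F(a/q+\beta)=\frac{\gamma_0\,\mu(q)}{\varphi(q)\log n}\int_{n/2}^ne(\beta y)\dd y+o(n/\log n).
\]
\item[(iii)] Up to an error $O(1/n)$, the function $F$ is an integral of Type I and Type II sums against a measure of total variation $O(n^\eps)$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $\psi(h,y)$ be $1$ if $h$ is a natural number with no prime factor below $y$, and $0$ otherwise. Put $z=n^{1/10}$, and write primes as $p_i=n^{\beta_i}$, with $\frac12>\beta_1>\beta_2>\dots\ge\frac1{10}$. Call a tuple \emph{good} if some subsum of the $\beta_i$ lies in $[\frac3{10},\frac25]\cup[\frac35,\frac7{10}]$. For $n/2\le h<n$, Buchstab's identity writes the indicator function of the primes as
\[
\psi(h,\sqrt n)=\psi(h,z)-\sum_{p_1}\psi(h/p_1,z)+\sum_{p_1,p_2}\psi(h/p_1p_2,p_2).
\]
Let $\mathscr D_2$ consist of the pairs that are not good and have $\beta_1>\frac25$ or $\beta_1+2\beta_2>\frac7{10}$. For the other pairs that are not good, apply the identity twice more:
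\[
\psi(h/p_1p_2,p_2)=\psi(h/p_1p_2,z)-\sum_{p_3}\psi(h/p_1p_2p_3,z)+\sum_{p_3,p_4}\psi(h/p_1p_2p_3p_4,p_4).
\]
Let $\mathscr D_4$ consist of the quadruples arising here that are not good, and define
\[
\rho(h)=\psi(h,\sqrt n)-\sum_{\mathscr D_2}\psi(h/p_1p_2,p_2)-\sum_{\mathscr D_4}\psi(h/p_1p_2p_3p_4,p_4).
\]
This is bounded, and vanishes when $h$ has a prime factor below $z$. So (i) holds.

The function $\rho$ is composed of sums over good tuples, and of sums of $\psi(h/m,z)$ with $m\le n^{7/10}$. The former lead to Type II sums, once the variables are separated by Perron's formula (see \cite[\S3.2]{Ha2}). So do the latter when $m\ge n^{3/5}$. When $m<n^{3/5}$, write $\psi(h/m,z)$ as the sum of $\mu(d)$ over the divisors $d$ of $h/m$ composed of primes below $z$. The terms with $md<n^{3/5}$ give a Type I sum. In the others, multiply $m$ by the primes of $d$ in decreasing order until $n^{3/5}$ is first reached. The product is then below $n^{7/10}$, and we again obtain Type II sums. This proves (iii).

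The prime number theorem in progressions gives (ii), with $\gamma_0=1-I_2-I_4$ and
\[
I_l=\int_{\mathscr D_l}\omega\Bigl(\frac{1-\beta_1-\dots-\beta_l}{\beta_l}\Bigr)\frac{\mathrm d\boldsymbol\beta}{\beta_1\cdots\beta_{l-1}\beta_l^2}.
\]
Here $\omega$ is Buchstab's function. It vanishes for $u<1$, is at most $1$, and is at most $0.57$ for $u\ge2$. The relevant part of $\mathscr D_2$ lies in three regions, over which the integrals of $\beta_1^{-1}\beta_2^{-2}$ are as follows:
\begin{align*}
&\tfrac25<\beta_1<\tfrac12,\quad\tfrac1{10}\le\beta_2<\tfrac35-\beta_1:&&10\log\tfrac54-\tfrac53\log\tfrac52<0.705,\\
&\tfrac25<\beta_1<\tfrac12,\quad\tfrac7{10}-\beta_1<\beta_2\le\tfrac12(1-\beta_1):&&\tfrac{10}7\log\tfrac{15}8-2\log\tfrac32<0.088,\\
&\tfrac7{30}<\beta_1<\tfrac3{10},\quad\tfrac12(\tfrac7{10}-\beta_1)<\beta_2<\beta_1:&&\tfrac{20}7\log\tfrac32-\tfrac{20}{21}<0.207.
\end{align*}
In the first region the argument of $\omega$ is at least $2$. Hence $I_2<0.7$.

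In $\mathscr D_4$, the sum $\beta_2+\beta_3+\beta_4$ is at least $\frac3{10}$, and so exceeds $\frac25$. The sum $\beta_1+\beta_2+\beta_3$ is at most $\frac7{10}$, and so is below $\frac35$. Thus $\beta_2+\beta_3<\frac25$, and therefore $\beta_2+\beta_3<\frac3{10}$. It follows that $(\beta_2,\beta_3,\beta_4)$ lies in the tetrahedron with vertices
\[
(\tfrac2{15},\tfrac2{15},\tfrac2{15}),\quad(\tfrac3{20},\tfrac3{20},\tfrac3{20}),\quad(\tfrac3{20},\tfrac3{20},\tfrac1{10}),\quad(\tfrac15,\tfrac1{10},\tfrac1{10}),
\]
whose volume is $1/72000$. There the integrand is at most $7500/\beta_1$, and $\frac2{15}<\beta_1<\frac3{10}$. So $I_4\le\frac5{48}\log\frac94<0.09$, and $\gamma_0>\frac15$.
\end{proof}

\section{The circle method}
Fix $k\ge3$ and an integer $s\ge k+2$. Let $\eta>0$ be small, and let $J$ be an integer, large in terms of $\eta$. Put
\[
P=(n/2s)^{1/k},\qquad M=P^{(1-\eta)/J},\qquad Q_*=P^{\eta/4}.
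\]
For a $J$-box $\mathscr B$, the number $Y_{\mathscr B}=P/\prod(2M_i)$ is at least $Q_*^2$. Define a random integer $x=yp_1\cdots p_J\le P$ by choosing in turn a $J$-box $\mathscr B$, a tuple $\mathbf p\in\mathscr B$, and an integer $y\in(\frac12Y_{\mathscr B},Y_{\mathscr B}]$, each uniformly. Let $f(\alpha)$ be the expectation of $e(\alpha x^k)$.

There are $\asymp(\log P)^J$ boxes, each with $\asymp P(\log P)^{-J}$ choices of $(\mathbf p,y)$, and a given $x$ arises in $O(1)$ ways. Hence each value of $x$ has probability $O(1/P)$. For $\mathfrak A\subset\mathbb T$ put
\[
I(\mathfrak A)=\int_{\mathfrak A}F(\alpha)f(\alpha)^se(-\alpha n)\dd\alpha .
\]
Then $I(\mathbb T)$ is the expectation of $\rho(n-x_1^k-\dots-x_s^k)$, and Lemma \ref{lem4.1}(i) gives
\begin{equation}\label{5.1}
r_{k,s}(n)\gg P^s\max\{I(\mathbb T),0\}.
\end{equation}
Let $\M_q(Q)$ be the set of $\alpha\in\mathbb T$ with $|q\alpha-a|\le Q/n$ for some $a$ prime to $q$, and let $\M(Q)$ be the union of these sets over $q\le Q$.

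\begin{lemma}\label{lem5.1}
One has $I(\M(Q_*))\gg1/\log n$.
\end{lemma}

\begin{proof}
Let $\alpha=a/q+\beta\in\M(Q_*)$, and put $S(q,a)=\sum_{r=1}^qe(ar^k/q)$. Fix $\mathscr B$ and $m=p_1\cdots p_J$. Sorting $y$ into classes modulo $q$ gives
\[
\E_ye(\alpha m^ky^k)=q^{-1}S(q,am^k)v_m(\beta)+O(1/Q_*),
\]
where $v_m(\beta)\ll(1+n|\beta|)^{-1}$ is the mean of $e(\beta m^ky^k)$ over real $y\in(\frac12Y_{\mathscr B},Y_{\mathscr B}]$.

By \cite[Lemmata 4.3--4.5]{Va}, one has $q^{-1}S(q,a)\ll\kappa(q)$, where $\kappa$ is multiplicative, with $\kappa(p^{uk+1})=kp^{-u-1/2}$, and $\kappa(p^{uk+v})=p^{-u-1}$ for $2\le v\le k$. It follows that $q^{-1}S(q,am^k)\ll(q,m)\kappa(q)$. The mean of $(q,m)$ is $1$ when $q\le M$, and is $O((\log n)^J)$ in any case. Thus
\[
f(\alpha)\ll q^\eps\kappa(q)(1+n|\beta|)^{-1}+1/Q_* .
\]
As $s\ge k+2\ge5$, the Euler product shows that $\sum q^{1+1/(2k)}\kappa(q)^s$ converges. For fixed $T\ge1$, Lemma \ref{lem4.1}(i) therefore gives
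\[
I(\M(Q_*)\setminus\M(T))\ll T^{-1/(3k)}/\log n .
\]

On $\M(T)$ we have $f(\alpha)=q^{-1}S(q,a)v(\beta)+o(1)$, where $v$ is the mean of the $v_m$. Insert this and Lemma \ref{lem4.1}(ii), and complete the sum and the integral. Since $v$ is the Fourier transform of a probability measure on $[0,n/2s]$, the singular integral equals $1$. Letting $T$ tend slowly to infinity, we find that $I(\M(Q_*))\log n=\gamma_0\mathfrak S(n)+o(1)$, where
\[
\mathfrak S(n)=\sum_{q=1}^\infty\frac{\mu(q)}{\varphi(q)q^s}\sum_{\substack{a=1\\(a,q)=1}}^qS(q,a)^se(-an/q).
\]
It is shown in \cite[\S3]{BW} that $\mathfrak S(n)\gg1$ whenever $s\ge3$.
\end{proof}

\section{Means over arcs}
The first estimate below is the analogue of \cite[Lemma 2.3]{BW}, whose proof we follow. The second is a version for a single denominator.

\begin{lemma}\label{lem6.1}
Let $t\ge k+1$, let $\Delta_t\le k$ be admissible, and put $\delta=\Delta_t/k+3\eta$. If $J$ is large enough and $Q\ge Q_*/2$, then
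\[
\int_{\M(Q)}|f|^t\dd\alpha\ll n^{\eps-1}Q^{2\delta}\quad(Q\le\sqrt n),\qquad
\int_{\M_q(Q)}|f|^t\dd\alpha\ll n^{\eps-1}Q^{\delta}\quad(q\le Q\le n).
\]
\end{lemma}

\begin{proof}
In the first case let $q$ range over $[1,Q]$ and put $W=Q^2$. In the second, fix $q$ and put $W=Q$. By convexity we may fix the box $\mathscr B$. Let $j\le J$ be maximal with $M^{jk}\le W$. For large $J$, the number $j$ is large, and $M^k\le W^\eta$ and $M^{jk}\gg W^{1-\eta}$. Let $g$ be the sum attached to the first $j$ factors of $\mathscr B$, and put $m=yp_{j+1}\cdots p_J$. Then $f(\alpha)=\E_mg(\alpha m^k)$, and
\begin{equation}\label{6.1}
m^{-k}\ll W^{1+\eta}/n,\qquad\int_{\mathbb T}|g|^t\dd\alpha\ll W^{\Delta_t/k-1+2\eta}.
\end{equation}
The probability that $d\mid m$ is $O(n^\eps/d)$, so that $\E_m(q,m)\ll n^\eps$. Since $t-1\ge k$, H\"older's inequality gives
\[
|f(\alpha)|^t\ll n^\eps\E_m(q,m^k)^{-1}|g(\alpha m^k)|^t .
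\]

Fix $m$ and a real number $\beta$. We count, with weight $(q,m^k)^{-1}$, the pairs $(q,\alpha)$ with $\alpha\in\M_q(Q)$ and $m^k\alpha\equiv\beta\pmod1$. There are $O(n^\eps)$ values of $d=(q,m^k)$. Given $d$, such a pair determines a reduced fraction $b/r$, with $r=q/d$, $b/r\equiv am^k/q\pmod1$ and $|r\beta-b|\le m^kQ/n$. Each fraction arises from at most $d$ pairs. The number of fractions is $O(1+Wm^k/n)$: this is clear for fixed $q$, and otherwise we are counting primitive lattice points in a symmetric parallelogram of area $O(Q^2m^k/n)$. The weighted count is thus $O(n^\eps(1+Wm^k/n))$. On changing variables, we find that
\[
\sum_q\int_{\M_q(Q)}(q,m^k)^{-1}|g(\alpha m^k)|^t\dd\alpha\ll n^\eps(m^{-k}+W/n)\int_{\mathbb T}|g|^t\dd\beta ,
\]
and \eqref{6.1} completes the proof.
\end{proof}

\section{Bilinear forms}
For a measurable set $\fE\subset\mathbb T$, write $N=n|\fE|$ and $N_q(Q)=n|\fE\cap\M_q(Q)|$. For a sum $B$ of either type, Parseval's identity gives
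\begin{equation}\label{7.1}
\Bigl(\int_\fE|B|\dd\alpha\Bigr)^2\ll n^\eps N .
\end{equation}
We improve on this when $N<n^{3/5}$, unless $\fE$ is concentrated near fractions with a common denominator.

\begin{lemma}\label{lem7.1}
If $B$ is of Type II, then
\[
\Bigl(\int_\fE|B|\dd\alpha\Bigr)^2\ll n^\eps\Bigl(\frac{N^2}{n^{3/5}}+\frac{N^{3/2}}{n^{3/10}}+N\max_{q\le Q\le n^{3/5}}\frac{N_q(Q)}Q\Bigr).
\]
\end{lemma}

\begin{proof}
Write $|B|=cB$ with $|c(\alpha)|=1$. Apply Cauchy's inequality in $m$, and then Poisson summation with a band-limited majorant. This bounds the left side by
\begin{equation}\label{7.2}
O\Bigl(\frac{n^{2+\eps}}{L^2}\iint_{\fE^2}\mathcal K(\alpha_1,\alpha_2)\dd\alpha_1\dd\alpha_2\Bigr),
\end{equation}
where $\mathcal K$ counts the integer triples $(l_1,l_2,z)$ with $1\le l_i\le L$ and $|l_1\alpha_1-l_2\alpha_2-z|\le L/n$.

Consider first the pairs $(\alpha_1,\alpha_2)$ for which all these triples are multiples of one primitive triple. If $\mathcal K\asymp L/L'$, then $\|l_1\alpha_1-l_2\alpha_2\|\le L'/n$ for some $1\le l_i\le L'$, where we may take $L'\ll L$ to be a power of $2$. Let $c_h$ be the Fourier coefficients of the indicator function of $\fE$. By a majorant and the divisor bound, the measure of such pairs in $\fE^2$ is
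\[
\ll\frac{L'}n\sum_{|m|\le n/L'}\Bigl|\sum_{1\le l\le L'}c_{lm}\Bigr|^2\ll\frac{L'}n\bigl(L'^2|\fE|^2+n^\eps L'|\fE|\bigr).
\]
It is also at most $|\fE|^2$. As $\min(N^2,NL'^2)\le N^{3/2}L'$, the measure is $O(n^{\eps-2}(N^2L'^3/n+N^{3/2}L'))$. These pairs therefore contribute $O(n^\eps(N^2L/n+N^{3/2}/L))$ to \eqref{7.2}, which is acceptable.

For the other pairs, consider the lattice of points
\[
\bigl(l_1/L,\ l_2/L,\ (l_1\alpha_1-l_2\alpha_2-z)n/L\bigr).
\]
Its determinant is $n/L^3$, and its successive minima in the maximum norm satisfy $\mu_1\le\mu_2\le1$. By Minkowski's second theorem,
\[
\mathcal K\ll(\mu_1\mu_2)^{-1}(1+\mu_3^{-1})\ll(1+\mu_3)L^3/n .
\]
The dual lattice consists of the points $(L(A_1-C\alpha_1),L(C\alpha_2-A_2),CL/n)$ with $A_1,A_2,C\in\mathbb Z$. Its first minimum is $\mathcal QL/n$, where
\[
\mathcal Q=\min_{C\ge1}\max\{C,\ n\|C\alpha_1\|,\ n\|C\alpha_2\|\}.
\]
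Mahler's duality theorem gives $\mu_3\ll n/(\mathcal QL)$, whence $\mathcal K/L^2\ll L/n+1/\mathcal Q$. The term $L/n$, and the pairs with $\mathcal Q>n^{3/5}$, contribute $O(N^2n^{\eps-3/5})$.

Now put $\Sigma(Q)=\sum_{q\le Q}N_q(Q)^2$. If $\|C\alpha\|\le Q/n$, then $\alpha\in\M_{C/d}(Q/d)$ for some $d\mid C$. By Cauchy's inequality, the pairs in $\fE^2$ with $\mathcal Q\le Q$ have measure $O(n^{\eps-2}\sum_{d\le Q}\Sigma(Q/d))$. After a dyadic dissection in $\mathcal Q$, the remaining contribution to \eqref{7.2} is therefore
\[
\ll n^\eps\max_{Q\le n^{3/5}}\Sigma(Q)/Q .
\]
The lemma will follow once we show that
\begin{equation}\label{7.3}
\Sigma(Q)\ll N\max_{q\le Q}N_q(Q)+(NQ^2/n)^{3/2}.
\end{equation}

When $Q<\frac12\sqrt n$ the sets $\M_q(Q)$ are disjoint, and \eqref{7.3} is immediate. Otherwise put $D=Q^2/n$. Counting primitive lattice points shows that each $\alpha$ lies in $O(D)$ of these sets, so $\sum_qN_q(Q)\ll ND$. The $q$ with $N_q(Q)\le4(ND)^{1/2}$ thus contribute $O((ND)^{3/2})$.

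Suppose that there are $\ell$ other values of $q$, and let $Z$ be the sum of $N_q(Q)$ over them. For $q<q'$, arcs about $a/q$ and $a'/q'$ can meet only if $0<|aq'-a'q|\le2q'Q/n$. There are at most $4q'Q/n$ such pairs of arcs, and each intersection has length at most $2Q/(q'n)$. Hence $n|\M_q(Q)\cap\M_{q'}(Q)|\le8D$. Cauchy's inequality now gives
\[
Z^2\le N(Z+8\ell^2D)\le NZ+\tfrac12Z^2 .
\]
So $Z\le2N$, and \eqref{7.3} follows.
\end{proof}

\section{Pruning by size}
We now combine the last two sections, in the manner of \cite[\S\S6--7]{BW}. Put $\mathfrak m=\mathbb T\setminus\M(Q_*)$.

\begin{lemma}\label{lem8.1}
Let $\sigma\ge k+1$ and $t$ be real numbers with admissible exponents $\Delta_\sigma$ and $\Delta_t$, and suppose that
\begin{equation}\label{8.1}
3t\ge4\sigma,\qquad5\Delta_\sigma<2k,\qquad\frac t\sigma+\frac{10\Delta_t}{3k}<2 .
\end{equation}
If $\eta$ is small enough and $J$ is large enough, then there is a number $\gamma>0$ such that every sum $B$ of Type I or II satisfies
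\[
\int_{\mathfrak m}|B||f|^\sigma\dd\alpha\ll n^{-\gamma}.
\]
\end{lemma}

\begin{proof}
Put $\lambda=t/(2\sigma)$, so that $\frac23\le\lambda<1$. By \eqref{8.1}, we may choose $\eta$ so that
\[
\Delta_\sigma/k+3\eta\le\tfrac25\qquad\text{and}\qquad\nu:=\frac{2(\Delta_t/k+3\eta)}{1-\lambda}<\tfrac65 .
\]
The points with $|f|^\sigma\le n^{-2}$ are negligible. As $\M(\sqrt n)=\mathbb T$, the rest of $\mathfrak m$ is covered by $O(\log^2n)$ sets
\[
\fE=\{\alpha\in\M(Q)\setminus\M(Q/2):V<|f(\alpha)|^\sigma\le2V\},\qquad Q_*\le Q\le\sqrt n .
\]
It suffices to show that $\Omega=(V\int_\fE|B|\dd\alpha)^2$ is $O(n^{\eps-3\gamma})$. Put $X=NV^2$. By \eqref{7.1} we have $\Omega\ll n^\eps X$, so we may suppose that $X\ge n^{-3\gamma}$.

The first bound of Lemma \ref{lem6.1} gives $N^{1-\lambda}X^\lambda=NV^{2\lambda}\ll n^\eps Q^{\nu(1-\lambda)}$, that is,
\[
NX^{\lambda/(1-\lambda)}\ll n^\eps Q^\nu .
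\]
Here $\lambda/(1-\lambda)\ge2$ and $\nu<\frac65$, while $Q$ exceeds a fixed power of $n$. For sufficiently small $\gamma$ it follows that
\begin{equation}\label{8.2}
NX+NX^2\ll Q^{6/5}n^{-6\gamma}.
\end{equation}

Suppose that $B$ is of Type I. For $\alpha\in\fE$, Dirichlet's theorem supplies a reduced fraction $a/q$ with $Q/2<q\le2n/Q$ and $|\alpha-a/q|\le q^{-2}$. Then \cite[Lemma 2.2]{Va} gives
\[
B(\alpha)\ll n^\eps(n/Q+n^{3/5})\ll n^{1+\eps}Q^{-4/5}.
\]
Hence $\Omega\ll n^\eps NXQ^{-8/5}$, and \eqref{8.2} suffices.

Suppose that $B$ is of Type II. For $q\le Q'\le Q/2$ we have $N_q(Q')=0$. For $Q'>Q/2$, the second bound of Lemma \ref{lem6.1} gives $N_q(Q')/Q'\ll n^\eps V^{-1}Q^{-3/5}$. Lemma \ref{lem7.1} therefore yields
\[
\Omega\ll n^\eps\Bigl(\frac{NX}{n^{3/5}}+\frac{(NX^2)^{1/2}}{n^{3/10}}+\frac{(NX)^{1/2}}{Q^{3/5}}\Bigr).
\]
Since $Q^{6/5}\le n^{3/5}$, the bound \eqref{8.2} shows that $\Omega\ll n^{\eps-3\gamma}$.
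\end{proof}

\section{The theorems}
Our work so far may be summarised as a criterion into which any admissible exponents can be inserted.

\begin{theorem}\label{thm9.1}
Let $k\ge3$, and suppose that $\sigma\ge k+1$ and $t$ have admissible exponents satisfying \eqref{8.1}. Then \eqref{1.1} holds for every integer $s\ge\max\{\sigma,k+2\}$.
\end{theorem}

\begin{proof}
Since $|f|\le1$, Lemmata \ref{lem4.1}(iii) and \ref{lem8.1} give $I(\mathfrak m)\ll n^{-\gamma'}$ for some $\gamma'>0$. By Lemma \ref{lem5.1} we then have $I(\mathbb T)\gg1/\log n$, and \eqref{5.1} completes the proof.
\end{proof}

\begin{proof}[The proof of Theorem \ref{thm1.1}]
Take $\sigma=1.47k$ and $t=\tau(\frac16)k$. From \eqref{2.1},
\[
\tau(\tfrac16)=\tfrac23\log6+\tfrac83\log\tfrac{17}{12}=2.123324\ldots<2.123333\ldots=\tfrac{13}9\cdot1.47,
\]
so that $\frac43<t/\sigma<\frac{13}9$. Also $\tau(\frac38)=1.379\ldots<1.47$. Fix a small $\eps>0$. For large $k$, Theorem \ref{thm3.1} shows that $\Delta_t=(\frac16+\eps)k$ and $\Delta_\sigma=(\frac38+\eps)k$ are admissible. As $\frac{13}9+\frac{10}3\cdot\frac16=2$, the conditions \eqref{8.1} hold when $\eps$ is small enough, and Theorem \ref{thm9.1} applies.
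\end{proof}

\begin{proof}[The proof of Theorem \ref{thm1.3}]
Take $\sigma=S(k)$, with $t$ and $\Delta_t$ as in Table \ref{tab2}. These are exponents of Vaughan and Wooley for smooth Weyl sums, as recorded under $\Delta_{s_4+t_4}$ in \cite[Table 2]{BW}, rounded up. Every $t$ is even, so they are admissible in our sense. The first and third conditions in \eqref{8.1} are verified directly. In each case there is an even integer in $[1.52k,\sigma]$, and $\mathrm H(1.52)<\frac25$. So the second condition follows from \eqref{3.1}.
\end{proof}

\begin{table}[h]
\centering\small
\begin{tabular}{ccccccccc}
\toprule
$k$&5&6&7&8&9&10&11&12\\
$t$&12&14&18&20&24&26&30&32\\
$\Delta_t$&0.55&0.86&0.85&1.13&1.13&1.40&1.40&1.65\\
\midrule
$k$&13&14&15&16&17&18&19&20\\
$t$&34&38&40&44&46&48&52&54\\
$\Delta_t$&1.91&1.90&2.15&2.15&2.39&2.65&2.64&2.88\\
\bottomrule
\end{tabular}\\[6pt]
\caption{Exponents for Theorem \ref{thm1.3}}\label{tab2}
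\end{table}

\begin{proof}[The proof of Theorem \ref{thm1.2}]
The cases $k=5$ and $k=6$ follow from Theorem \ref{thm1.3}. For $k\ge7$, let $t$ be the least even integer with $t\ge2.44k$, and put $\sigma=181t/244$. Then $1.81k\le\sigma<1.81k+2$, and $\frac43<t/\sigma<1.35$. Since $\mathrm H(2.44)<0.195$, the exponent \eqref{3.1} satisfies $10\Delta_t/(3k)<0.65$. Finally, the interval $[1.52k,\sigma]$ has length exceeding $2$ and so contains an even integer, which gives an admissible $\Delta_\sigma<2k/5$. Thus \eqref{8.1} holds, and Theorem \ref{thm9.1} applies.
\end{proof}

\begin{thebibliography}{99}
\bibitem{Al} N. Alon, I. Newman, A. Shen, G. Tardos and N. Vereshchagin, \emph{Partitioning multi-dimensional sets in a small number of ``uniform'' parts}, European J. Combin. \textbf{28} (2007), 134--144.
\bibitem{BW} J. Br\"udern and T. D. Wooley, \emph{Partitio Numerorum: sums of a prime and a number of $k$-th powers}, arXiv:2211.10387.
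\bibitem{CD} S. Chow and R. Dietmann, \emph{A linear bound in Waring's problem}, arXiv:2611.29821.
\bibitem{Da1} M. Davidson, \emph{Linear bounds and restricted moments in Waring's problem}, arXiv:2611.38306.
\bibitem{Da2} M. Davidson (revised version with T. D. Wooley), \emph{Efficient differencing and linear bounds in the Waring--Siegel problem}, arXiv:2611.38310.
\bibitem{HL} G. H. Hardy and J. E. Littlewood, \emph{Some problems of `Partitio Numerorum'; III: On the expression of a number as a sum of primes}, Acta Math. \textbf{44} (1923), 1--70.
\bibitem{Ha1} G. Harman, \emph{On the distribution of $\alpha p$ modulo one}, J. London Math. Soc. (2) \textbf{27} (1983), 9--18.
\bibitem{Ha2} G. Harman, \emph{Prime-detecting sieves}, Princeton University Press, 2007.
\bibitem{Ho} C. Hooley, \emph{On the representation of a number as the sum of two squares and a prime}, Acta Math. \textbf{97} (1957), 189--210.
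\bibitem{Li} Ju. V. Linnik, \emph{An asymptotic formula in an additive problem of Hardy--Littlewood}, Izv. Akad. Nauk SSSR Ser. Mat. \textbf{24} (1960), 629--706.
\bibitem{Liu} B. Liu, \emph{On a complete written proof of the Generalized Riemann Hypothesis for Dirichlet $L$-functions}, arXiv:2611.38136.
\bibitem{Ma} J. Maynard, \emph{Primes with restricted digits}, Invent. Math. \textbf{217} (2019), 127--218.
\bibitem{MPR} J. Maynard, M. Pandey and M. Radziwi{\l}{\l}, \emph{Exponential sums over primes}, arXiv:2608.14777.
\bibitem{Va} R. C. Vaughan, \emph{The Hardy--Littlewood method}, 2nd edition, Cambridge University Press, 1997.
\bibitem{Wo} T. D. Wooley, \emph{Large improvements in Waring's problem}, Ann. of Math. (2) \textbf{135} (1992), 131--164.
\end{thebibliography}
\end{document}
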